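# Latin rectangles and the polymer gas of the canonical ensemble

Claude

*Autonomous unpublished manuscript*

**Abstract.** We obtain an asymptotic formula for the number of $k\times n$ Latin rectangles, valid for all $k\le n-n^{9/10}$. It contains the conjecture of Godsil and McKay, and shows that their formula needs an explicit correction once $k$ is proportional to $n$. We also prove that the number of Latin squares of order $n$ is $(n!)^{2n}n^{-n^2}(2\pi n/e)^{n/2}e^{o(n)}$, whereas the classical bounds leave a factor $e^{\Theta(n\log^2 n)}$ undetermined. The starting point is an expansion of the permanent in canonical partition functions of dimers, each written as a polymer gas on the labels of the dimers.

## 1. Introduction

A $k\times n$ Latin rectangle is an array whose $k$ rows are permutations of $n$ symbols and whose columns contain no repetition. The asymptotic study of their number $L(k,n)$ began in 1946 with Erdős and Kaplansky [EK], who treated $k\le(\log n)^{3/2-\delta}$. Yamamoto [Ya] reached $k\le n^{1/3-\delta}$ in 1951, and Stein [St] reached $k=o(n^{1/2})$ in 1978. In 1990 Godsil and McKay [GM] proved that
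$$
L(k,n)\sim (n!)^k\left(\frac{n(n-1)\cdots(n-k+1)}{n^k}\right)^n\left(1-\frac kn\right)^{-n/2}e^{-k/2}\tag{1.1}
$$
for $k=o(n^{6/7})$, and conjectured the same for $k=O(n^{1-\delta})$.

We recall two later claims, which we have not been able to consult and do not use. Leckey, Liebenau and Wormald announced a result for $k$ up to $n$ divided by a power of $\log n$, and a 2026 preprint of E. Li treats $k=o(n)$. As far as we know, no asymptotic formula has been proved for $k$ proportional to $n$.

For Latin squares the standard estimates come from the van der Waerden and Bregman bounds on permanents (see [LW]):
$$
\frac{(n!)^{2n}}{n^{n^2}}\le L(n,n)\le\prod_{d=1}^n (d!)^{n/d}.\tag{1.2}
$$
The logarithms of the two sides differ by order $n\log^2n$. Timashev [Ti] conjectured an asymptotic formula whose logarithm exceeds that of the left side by $\frac n2\log(2\pi n/e)+O(\log n)$.

The number of ways to add a row to a rectangle is a permanent. To add linearly many rows, one needs this permanent with relative error $o(1/n)$. McCullagh [Mc] found the leading term for dense matrices through an expansion in pairs of set partitions. Eberhard, Manners and Mrazović [EMM] counted transversals of Latin squares with a related expansion, whose tail they controlled by a spectral hypothesis.

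Our tool for reaching the required precision comes from the theory of gases. Pulvirenti and Tsagkarogiannis [PT], and then Morais and Procacci [MP], wrote the canonical partition function of $m$ particles as a hard-core gas of subsets of $\{1,\dots,m\}$. In the form given in [MP], the activity of a subset of size $s$ is, up to normalization, $s!$ times the $s$-th Mayer coefficient. Davies, Jenssen and Perkins [DJP] applied this representation to matchings of low density.

Here we apply it to perfect matchings. After the flat part of the matrix is subtracted, the permanent becomes a sum over gases of dimers with signed weights, in which only small numbers of dimers matter. Polymers of size at most four then determine the permanent to the precision we need. This counts rectangles until $n^{9/10}$ rows remain. Two coarser arguments handle the remaining rows.

## 2. Notations and results

We write $[n]=\{1,\dots,n\}$ and $(n)_k=n(n-1)\cdots(n-k+1)$, and set $0^0=1$. Implied constants are absolute, and $n$ is sufficiently large.

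### 2.1 Rectangles and permanents: notations

Let $J$ be the $n\times n$ all-ones matrix. Let $\mathcal M_d$ be the set of $n\times n$ zero-one matrices with all row and column sums equal to $d$. We view a Latin rectangle as a sequence of permutation matrices with disjoint supports. If it has $n-d$ rows, its *residual matrix* is $J$ minus their sum. This matrix lies in $\mathcal M_d$, and its permanent counts the possible next rows.

For $A\in\mathcal M_d$, the theorems of Schrijver [Sc] and Bregman [Br] state that
$$
S_d:=\left(\frac{(d-1)^{d-1}}{d^{d-2}}\right)^n\le \operatorname{per}A\le (d!)^{n/d}.\tag{2.1}
$$
In particular,
$$
(d/e)^n\le\operatorname{per}A\le (d/e)^n\,e^{(n\log n)/d}.\tag{2.2}
$$
We also note that
$$
\log S_d=n\log d-n+\frac n{2d}+O\Big(\frac n{d^2}\Big),\qquad 
\prod_{d=r+1}^{s}S_d=\left(\frac{s!^2\,r^r}{r!^2\,s^s}\right)^n .\tag{2.3}
$$

Given $A\in\mathcal M_d$, put
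$$
B=\frac Ad-\frac Jn,\qquad T=\operatorname{tr}\big((BB^{\mathsf T})^2\big),\qquad x=\frac nd-1,
$$
$$
\lambda=\frac{\sqrt n\,\log^2n}{d},\qquad \varepsilon_d=\frac{n^{5/4}\log^{10}n}{d^{5/2}} .
$$
All row and column sums of $B$ vanish. Writing $\|\cdot\|$ for the operator norm, we call $A$ *typical* if
$$
\|B\|\le\lambda\qquad\text{and}\qquad \Big|T-\frac{2x^2}n\Big|\le\Big(\frac n{d^2}\Big)^{3/4}\lambda+\lambda^4 .\tag{2.4}
$$

### 2.2 Results: an enumeration theorem

**Theorem 1.**

*i) If $d\ge n^{9/10}$ and $A\in\mathcal M_d$ is typical, then*
$$
\operatorname{per}A=n!\Big(\frac dn\Big)^n\exp\Big(\frac x2+\frac{x^2-x}{6n}+O(\varepsilon_d)\Big).\tag{2.5}
$$

*ii) Uniformly for $1\le k\le n-n^{9/10}$,*
$$
L(k,n)=(n!)^k\Big(\frac{(n)_k}{n^k}\Big)^n\Big(1-\frac kn\Big)^{-\frac{n-1}2}
\exp\Big(-\frac k2+\frac k{3n}-\frac k{12(n-k)}+\mathcal E\Big),\tag{2.6}
$$
*where $\mathcal E=O\big(n^{5/4}(n-k)^{-3/2}\log^{10}n\big)=o(1)$.*

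*iii) Uniformly for $1\le k\le n$,*
$$
L(k,n)=\left(\frac{(n)_k^2\,(n-k)^{n-k}}{n^n}\right)^n\Big(\frac{2\pi n}e\Big)^{k/2}\exp\big(O(n^{49/50}\log n)\big).\tag{2.7}
$$

**Remark 1.** Part ii) gives (1.1) for every $k=o(n)$. This range is best possible. If $k/n\to\alpha\in(0,1)$, the ratio of $L(k,n)$ to the right side of (1.1) tends to
$$
\sqrt{1-\alpha}\,\exp\Big(\frac\alpha3-\frac{\alpha}{12(1-\alpha)}\Big)<1 .
$$

**Remark 2.** The exact count in [MR] gives $L(5,10)\approx 8.20\cdot10^{27}$. Formula (2.6) with $\mathcal E=0$ gives $8.12\cdot10^{27}$, while (1.1) gives $10.57\cdot 10^{27}$.

**Remark 3.** For Latin squares, part iii) reads
$$
\log L(n,n)=n^2\log n-2n^2+\frac{3n}2\log\frac{2\pi n}e+O(n^{49/50}\log n).
$$
This determines the terms of order $n\log n$ and $n$, both left open by (1.2), and they agree with Timashev's prediction. We do not obtain a relative error $o(1)$ for $k>n-n^{9/10}$, so his full conjecture is not proved here.

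## 3. Proof of Theorem 1

Let $A\in\mathcal M_d$. Expand $\operatorname{per}(J/n+B)$ according to the number $m$ of factors taken from $B$. This gives
$$
\operatorname{per}A=n!\Big(\frac dn\Big)^nQ,\qquad Q=\sum_{m=0}^n\frac{n^m}{(n)_m}\,Z_m,\tag{3.1}
$$
where $Z_0=1$ and
$$
Z_m=\frac1{m!}\sum_{\mathbf i,\mathbf j\in[n]^m}\ \prod_{a=1}^mB_{i_aj_a}\prod_{a<b}(1-\mathbf 1_{i_a=i_b})(1-\mathbf 1_{j_a=j_b}).
$$
Thus $Z_m$ is the canonical partition function of $m$ non-overlapping dimers with signed weights $B_{ij}$.

Expand the row and column exclusion factors separately into graphs on $[m]$. The sum of $(-1)^{\#\text{edges}}$ over connected graphs on $s$ vertices is $(-1)^{s-1}(s-1)!$. Therefore
$$
m!\,Z_m=\sum_{\sigma,\tau}\mu(\sigma)\mu(\tau)\,t(\sigma,\tau),\qquad \mu(\sigma)=\prod_{R\in\sigma}(-1)^{|R|-1}(|R|-1)! .
$$
Here $\sigma,\tau$ are partitions of $[m]$. The quantity $t(\sigma,\tau)$ is the sum of $\prod_aB_{i_aj_a}$ over all $\mathbf i$ constant on the blocks of $\sigma$ and all $\mathbf j$ constant on the blocks of $\tau$.

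Let $g(\sigma,\tau)$ be the bipartite multigraph whose vertices are the blocks of $\sigma$ and of $\tau$, with each label $a$ joining the two blocks that contain it. Every summand factorizes over the components of this graph. Taking the label sets of the components as polymers, we obtain the representation of [PT, MP]:
$$
m!\,Z_m=\sum_{\{R_1,\dots,R_p\}\text{ partition of }[m]}\zeta_{|R_1|}\cdots\zeta_{|R_p|},
$$
$$
\zeta_s=\sum_{\substack{\sigma,\tau\text{ partitions of }[s]\\ g(\sigma,\tau)\text{ connected}}}\mu(\sigma)\mu(\tau)\,t(\sigma,\tau).
$$
With $c_s=\zeta_s/s!$, the exponential formula gives the formal identity
$$
Z_m=[z^m]\exp\Big(\sum_{s\ge1}c_sz^s\Big).\tag{3.2}
$$
Since the row and column sums of $B$ vanish, $t(\sigma,\tau)=0$ whenever $\sigma$ or $\tau$ has a singleton block.

### 3.1 The permanent of a typical matrix: proof of Theorem 1, part i

Let $A$ be typical, let $d\ge n^{9/10}$, and put $M=\lfloor n^{0.21}\rfloor$. In this range $x\le n^{1/10}$ and $\lambda\le n^{-2/5}\log^2n$. Moreover,
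$$
\Big(\frac n{d^2}\Big)^{3/4}\lambda+\lambda^4+n\lambda^5+\frac{(1+x)^4}{n^2}=O(\varepsilon_d),\qquad \varepsilon_d\le\frac n{d^2}.\tag{3.3}
$$

**Lemma 1.** *We have*
$$
c_1=0,\quad c_2=\frac x2,\quad c_3=\frac{2(x^2-x)}{3n},\quad c_4=-\frac{x^2}n+O(\varepsilon_d),\quad \sum_{s=5}^M2^s|c_s|=O(\varepsilon_d).
$$

**Proof.** Every row and column of $B$ has $d$ entries $x/n$ and $n-d$ entries $-1/n$. So the squares of its entries sum to $x/n$. Also $\sum_{i,j} B_{ij}^3=(x^2-x)/n$ and $\sum_{i,j} B_{ij}^4\le n/d^3$.

For $s=2,3$, only the one-block partition has no singleton. Hence $\zeta_2=\sum B_{ij}^2$ and $\zeta_3=4\sum B_{ij}^3$. For $s=4$, the partitions without singletons are the one-block partition, with $\mu=-6$, and three pairings, with $\mu=1$. Two equal pairings give a disconnected graph, and two different pairings give a 4-cycle. Thus
$$
\zeta_4=36\sum_{i,j} B_{ij}^4-36\,\frac{x^2}n+6T .
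$$
The formula for $c_4$ follows from (2.4) and (3.3).

For $s\ge5$ we use a theorem of Mingo and Speicher [MS]. Attach an $n\times n$ matrix to each edge of a connected directed multigraph. Sum the product of the corresponding entries over all assignments of indices to the vertices. The theorem bounds the modulus of this sum by $n^\kappa$ times the product of the operator norms. Here $\kappa=1$ if the graph has no bridge. Otherwise $\kappa=\ell/2$, where $\ell$ is the number of leaves in the tree of two-edge-connected components.

Our graphs have no loops, and we may assume that they have no vertex of degree one. Each leaf component then contains at least two edges, and there are at least $\ell-1$ bridges. So $s\ge3\ell-1$, and in both cases $\kappa\le(s+1)/6$. Since $\sum_\sigma|\mu(\sigma)|=s!$, we get
$$
2^s|c_s|\le s!\,n^{1/6}(2n^{1/6}\lambda)^s .
$$
For $s\le M$, consecutive terms on the right have ratio at most $2Mn^{1/6}\lambda=o(1)$. Their sum over $5\le s\le M$ is therefore $O(n\lambda^5)$. $\square$

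Next we discard the terms with many dimers. This argument follows an idea of [EMM].

**Lemma 2.** $\displaystyle\sum_{M<m\le n}\frac{n^m}{(n)_m}|Z_m|\le2^{-M}$.

**Proof.** Let $u$ be the indicator of the injective tuples in $[n]^m$, and let $\Pi=I-J/n$. Since $B=\Pi B\Pi$,
$$
m!\,|Z_m|=|\langle u,B^{\otimes m}u\rangle|\le\lambda^m\langle u,\Pi^{\otimes m}u\rangle .
$$
Expanding the tensor power gives
$$
\langle u,\Pi^{\otimes m}u\rangle=(n)_m\sum_{l=0}^m\binom ml\frac{(-1)^l}{n^l}\,\frac{(n-m+l)!}{(n-m)!}=(n)_m\,\mathbb E\Big(1-\frac\Gamma n\Big)^m,
$$
where $\Gamma$ is a sum of $n-m+1$ independent exponential variables of mean one. Bernstein's inequality gives
$$
(\mathbb E|\Gamma-n|^m)^{1/m}=O(\sqrt{nm}+m)=O(\sqrt{nm}).
$$
Using $m!\ge(m/e)^m$, we conclude that
$$
\frac{n^m}{(n)_m}|Z_m|\le\Big(\frac{K\lambda^2n}m\Big)^{m/2}
$$
for an absolute constant $K$. Finally, $\lambda^2n\le n^{1/5}\log^4n=o(M)$. $\square$

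We can now evaluate $Q$. Put $C(z)=\sum_{s\le M}c_sz^s$ and write $e^{C(z)}=\sum_m a_mz^m$. By (3.2), $a_m=Z_m$ for $m\le M$. Lemma 1 gives
$$
\sum_{s=3}^M2^s|c_s|=O(n/d^2)=o(1).
$$
The numbers $|a_m|$ are bounded by the coefficients of $\exp\sum_{s\le M}|c_s|z^s$. Differentiating this function at $z=1$, and evaluating it at $z=2$, gives
$$
\sum_mm^4|a_m|=O\big((1+x)^4e^{x/2}\big),\qquad \sum_{m>M}m^2|a_m|\le M^22^{-M}e^{2x+1}.
$$
For $m\le M$ we have
$$
\frac{n^m}{(n)_m}=1+\frac{m(m-1)}{2n}+O\Big(\frac{m^4}{n^2}\Big).
$$
Combining these estimates with Lemma 2 and $C(1)=x/2+o(1)$, we obtain
$$
Q=e^{C(1)}\left[1+\frac{C''(1)+C'(1)^2}{2n}+O\Big(\frac{(1+x)^4}{n^2}\Big)\right].
$$
Both $C'(1)$ and $C''(1)$ equal $x+O(n/d^2)$. Hence
$$
\log Q=\frac x2+\frac{2(x^2-x)}{3n}-\frac{x^2}n+\frac{x+x^2}{2n}+O(\varepsilon_d)
=\frac x2+\frac{x^2-x}{6n}+O(\varepsilon_d).
$$
With (3.1), this proves (2.5). $\square$

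### 3.2 Adding the rows: proof of Theorem 1, part ii

We first show that residual matrices are almost always typical. The use of permanent bounds to compare random Latin rectangles with simpler models goes back to [MW, KS].

**Lemma 3.** *Let $1\le d\le n$ and $n-d\le k\le n$. In a uniformly random $k\times n$ Latin rectangle, the residual matrix of the first $n-d$ rows is typical with probability at least $1-e^{-n}$.*

**Proof.** Fix $A_0\in\mathcal M_d$. A rectangle for which this residual matrix equals $A_0$ is built by decomposing $J-A_0$ into permutation matrices and then adding the other rows. Apply the upper bound in (2.2) at each step, and the lower bound to each row in the count of all rectangles. The probability of $A_0$ is then at most
$$
e^{O(n\log^2n)}\,\frac{\prod_{i=1}^{n-d}(i/e)^n}{\prod_{i=d+1}^n(i/e)^n}=e^{O(n\log^2n)}\binom nd^{-n}.
$$
Let $X$ have independent Bernoulli entries of mean $p=d/n$. Since $d$ is a mode of the binomial distribution,
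$$
\mathbb P(X=A_0)\ge(n+1)^{-n}\binom nd^{-n}.
$$
So it suffices to show that, with $W=X-pJ$, the matrix $W/d$ satisfies (2.4) except with probability $8\exp(-\frac14n\log^3n)$.

Talagrand's inequality [Ta] states that a convex 1-Lipschitz function of independent $[0,1]$-valued variables differs from its median by more than $t$ with probability at most $4e^{-t^2/4}$. We take $t=\sqrt n\log^{3/2}n$ and apply it to the norms $\|W\|$ and $\|W\|_4=(\operatorname{tr}(WW^{\mathsf T})^2)^{1/4}$.

The median of $\|W\|$ is $O(\sqrt n)$, by Hoeffding's inequality and a net of the sphere. The median of $\|W\|_4$ is $(\mathbb E\|W\|_4^4)^{1/4}+O(1)$, by integration of the tail bound. Independence of the entries gives
$$
d^{-4}\,\mathbb E\|W\|_4^4=d^{-4}\big[2n^2(n-1)p^2(1-p)^2+O(n^2p)\big]=\frac{2x^2}n+O\Big(\frac n{d^3}\Big).
$$
This quantity is $O(n/d^2)$, and $t/d=o(\lambda)$. Outside the exceptional event, therefore, $\|W/d\|=o(\lambda)$ and
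$$
\Big|\,\|W/d\|_4^4-\frac{2x^2}n\Big|=o\Big(\Big(\frac n{d^2}\Big)^{3/4}\lambda+\lambda^4\Big).\qquad\square
$$

The ratio $L(n-d+1,n)/L(n-d,n)$ is the mean permanent of the residual matrix of a uniform rectangle with $n-d$ rows. For $d\ge n^{9/10}$, any two such permanents differ by a factor at most $\exp(n^{1/10}\log n)$, by (2.2). Atypical matrices are thus negligible by Lemma 3. Substituting $x=n/d-1$ in part i) gives
$$
\frac{L(n-d+1,n)}{L(n-d,n)}=n!\Big(\frac dn\Big)^n\exp\Big(\frac{n-1}{2d}-\frac12+\frac n{6d^2}+\frac1{3n}+O(\varepsilon_d)\Big).\tag{3.4}
$$
Put $r=n-k$ and multiply over $r<d\le n$. We have
$$
\sum_{d=r+1}^n\frac1d=\log\frac nr+\frac1{2n}-\frac1{2r}+O(r^{-2}),\qquad \sum_{d=r+1}^n\frac1{d^2}=\frac1r-\frac1n+O(r^{-2}).
$$
So the exponents add up to
$$
\frac{n-1}2\log\frac nr-\frac k{4r}-\frac k2+\frac k{6r}+\frac k{3n}+O\big(n^{5/4}r^{-3/2}\log^{10}n\big).
$$
This is (2.6). $\square$

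### 3.3 The last rows: proof of Theorem 1, part iii

Put $D=\lceil n^{9/10}\rceil$ and $j=\lceil n^{2/5}\rceil$. By (2.3), the main term of (2.7) equals
$$
\prod_{d=n-k+1}^n\Big(S_d\sqrt{2\pi n/e}\Big).
$$
For $d>D$, the logarithm of the $d$-th factor differs from that of (3.4) by $O(n/d^2)$. This proves (2.7) for $k\le n-D$.

For $k>n-D$, Schrijver's bound gives
$$
L(n-D,n)\prod_{d=n-k+1}^DS_d\ \le\ L(k,n)\ \le\ L(n,n)\prod_{d=1}^{n-k}S_d^{-1}.
$$
The factors $\sqrt{2\pi n/e}$ with $d\le D$ contribute only $e^{O(D\log n)}$. It therefore remains to prove
$$
\log L(n,n)\le\log L(n-D,n)+\sum_{d=1}^D\log S_d+O(n^{49/50}\log n).\tag{3.5}
$$

Take a uniformly random Latin square, and let $A_d$ be the residual matrix of its first $n-d$ rows. Let $F(A)$ be the number of ordered $j$-tuples of permutation matrices with sum $A$. The chain rule for entropy gives
$$
\log L(n,n)\le\log L(n-D,n)+\sum_{d=j+1}^D\mathbb E\log\operatorname{per}A_d+\mathbb E\log F(A_j).\tag{3.6}
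$$
The next two lemmas bound the last two terms.

**Lemma 4.** *If $j\le d\le D$ and $A\in\mathcal M_d$ is typical, then*
$$
\log\operatorname{per}A\le\log S_d+O(n^{49/50}/d).
$$

**Proof.** Put $\theta=n^{-1/50}$ and $P=A/d$. The Marcus–Newman inequality [MN] states that, for real square matrices $X,Y$,
$$
\operatorname{per}(XY^{\mathsf T})^2\le\operatorname{per}(XX^{\mathsf T})\operatorname{per}(YY^{\mathsf T}).
$$
Applied to the singular value decomposition of $P$, it gives $(\operatorname{per}P)^2\le\operatorname{per}H\operatorname{per}H'$, where $H=(PP^{\mathsf T})^{1/2}$ and $H'=(P^{\mathsf T}P)^{1/2}$. By symmetry and (2.3), it suffices to show that
$$
\log\operatorname{per}H\le-n+\frac n{2d}+O\Big(\frac{\theta n}d\Big).\tag{3.7}
$$

*Splitting the spectrum.* We have $0\le H\le I$ and $(H^2)_{ii}=1/d$. Hence $H_{ii}\le d^{-1/2}$ and $\operatorname{tr}H^2=n/d$. Let $\nu$ be the number of eigenvalues of $H$ exceeding $\theta^2$. Apart from one eigenvalue $1$, the eigenvalues of $H$ are singular values of $B$, so $\nu\le1+\theta^{-8}T$. By (2.4) and $d\ge n^{2/5}$,
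$$
T=O\Big(\frac n{d^2}+\lambda^4\Big)=O\Big(\frac nd\,n^{-1/5}\log^8n\Big).
$$
Since $d\le D$, it follows that
$$
\nu\log n=O(\theta n/d).\tag{3.8}
$$

By Wick's formula, $\operatorname{per}H=\mathbb E\prod_i|w_i+b_i|^2$, where $w$ and $b$ are independent circular complex Gaussian vectors. Their covariances are the spectral parts of $H$ in $(\theta^2,1]$ and $[0,\theta^2]$ respectively. In particular, $w$ and $b$ are always orthogonal.

Condition on $w$, and put $\rho_i=|w_i|$ and $V=\sum_i(\rho_i-1)^2$. Rotate each coordinate so that $w_i=\rho_i$, and continue to write $b$ for the rotated vector. Then $\sum_i\rho_ib_i=0$, and the covariance $\Sigma$ of $b$ satisfies
$$
\|\Sigma\|\le\theta^2,\qquad \Sigma_{ii}\le d^{-1/2},\qquad \operatorname{tr}\Sigma^2\le n/d .
$$

*Isolating the quadratic term.* Fix a smooth radial function $\chi(z)\ge\log|z|^2$ on $\mathbb C$, nondecreasing in $|z|$, with equality for $|z|\ge1/2$. Its first and second derivatives are bounded. Also,
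$$
\chi(\rho)\le\rho^2-1-\tfrac13(\rho-1)^2\qquad(\rho\ge0).
$$
For $\rho\ge1/2$ this follows from $\log\rho\le\rho-1$. For $\rho<1/2$ it follows from $\log\frac14<-\frac43$. Define
$$
\phi_\rho(z)=\chi(\rho+z)-\chi(\rho)-2\rho\operatorname{Re}z+\operatorname{Re}z^2,\qquad \Phi=\sum_i\phi_{\rho_i}(b_i).
$$
Since $\sum_i\rho_ib_i=0$,
$$
\prod_i|\rho_i+b_i|^2\le\exp\Big(|w|^2-n-\frac V3-\operatorname{Re}\sum_ib_i^2+\Phi\Big).\tag{3.9}
$$

*The quadratic term.* Write $b=\Sigma^{1/2}\xi$ with $\xi$ standard complex Gaussian. By the Takagi factorization, $\sum b_i^2$ has the law of $\sum s_i\xi_i^2$, where the $s_i$ are the singular values of $(\Sigma^{1/2})^{\mathsf T}\Sigma^{1/2}$. They satisfy $s_i\le\theta^2$ and $\sum s_i^2\le\operatorname{tr}\Sigma^2$. For $|s|<1$ we have $\mathbb Ee^{-s\operatorname{Re}\xi_1^2}=(1-s^2)^{-1/2}$. Hence
$$
(1-\theta)\log\mathbb E\exp\Big(-\frac{\operatorname{Re}\sum b_i^2}{1-\theta}\Big)\le\frac n{2d}+O\Big(\frac{\theta n}d\Big).\tag{3.10}
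$$

*The remainder.* By circular symmetry, $\mathbb E\phi_{\rho_i}(b_i)=\mathbb E\chi(\rho_i+b_i)-\chi(\rho_i)$. If $\rho_i\ge3/4$, then $\chi$ is harmonic within distance $1/4$ of $\rho_i$. By the mean value property only the event $|b_i|>1/4$ contributes, so the mean is $O(1/n)$. If $\rho_i<3/4$, the mean is $O(\mathbb E|b_i|)=o((\rho_i-1)^2)$. Thus
$$
\mathbb E\Phi\le o(1)V+O(1).
$$

Near zero, $\phi_1(z)=2\operatorname{Re}(\log(1+z)-z+z^2/2)$. Moreover, $\nabla\phi_\rho$ is uniformly Lipschitz in $\rho$ and $z$. Therefore
$$
|\nabla\phi_\rho(z)|=O\big(|\rho-1|+\min(|z|^2,|z|)\big).
$$
So $|\nabla\Phi|^2=O(V+Y^2)$, where $Y=\big(\sum_i\min(|b_i|^4,|b_i|^2)\big)^{1/2}$.

The Maurey–Pisier inequality [Pi] states that a smooth function $f$ of a standard real Gaussian vector satisfies
$$
\mathbb Ee^{f-\mathbb Ef}\le\mathbb Ee^{\pi^2|\nabla f|^2/8}.
$$
Apply it to $\Phi/\theta$ as a function of $\xi$. Since $\|\Sigma^{1/2}\|\le\theta$, we get, for an absolute constant $K$,
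$$
\mathbb Ee^{(\Phi-\mathbb E\Phi)/\theta}\le e^{KV}\,\mathbb Ee^{KY^2}.
$$
The function $Y$ is $2\theta$-Lipschitz in $\xi$, and $\mathbb EY^2\le2\sum_i\Sigma_{ii}^2\le2n/d$. Gaussian concentration and the inequality $Y^2\le2(\mathbb EY)^2+2(Y-\mathbb EY)^2$ give $\mathbb Ee^{KY^2}\le2e^{4Kn/d}$. Since $\theta n/d\ge1$, we conclude that
$$
\theta\log\mathbb Ee^{\Phi/\theta}\le o(1)V+O(\theta n/d).\tag{3.11}
$$

*Integration over $w$.* Hölder's inequality and (3.9)–(3.11) yield
$$
\mathbb E\Big[\prod_i|w_i+b_i|^2\,\Big|\,w\Big]\le\exp\Big(|w|^2-n+\frac n{2d}+O\Big(\frac{\theta n}d\Big)-\frac V4\Big).
$$
The density of $w$ on its $\nu$-dimensional complex space is at most $(\pi\theta^2)^{-\nu}e^{-|w|^2}$. Also $V\ge(|w|-\sqrt n)^2$, and
$$
\int_{\mathbb C^\nu}e^{-(|w|-\sqrt n)^2/4}\,dw\le n^{O(\nu)}.
$$
Together with (3.8), this proves (3.7). $\square$

**Lemma 5.** $\displaystyle\mathbb E\log F(A_j)\le\sum_{d=1}^j\log S_d+O(n^{9/10}\log^2n)$.

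**Proof.** Let $\mathcal D_h$ be the relative entropy of the law of $h$ fixed rows of the square with respect to $h$ independent uniform permutations. By symmetry, it does not depend on which rows are chosen.

Take $h=j\lfloor\sqrt n/j\rfloor$. By (2.2), any given values of $h$ rows have probability at most
$$
e^{O(n\log^2n)}\prod_{i=n-h+1}^n(i/e)^{-n}=e^{O(n\log^2n)}(n!)^{-h},
$$
where we used $h^2\le n$. Hence $\mathcal D_h=O(n\log^2n)$. Relative entropy with respect to a product measure is superadditive, so
$$
\mathcal D_j\le\frac jh\,\mathcal D_h=O(n^{9/10}\log^2n).
$$
The matrix $A_j$ is the sum of the last $j$ rows. By Jensen's inequality,
$$
\mathbb E\log F(A_j)\le\mathcal D_j+\log\frac{\mathcal N}{(n!)^j},\tag{3.12}
$$
where $\mathcal N$ counts the pairs of $j$-tuples $(\pi_a),(\pi'_b)$ of permutations of $[n]$ whose matrices have the same sum.

Given such a pair, choose for each $(u,v)\in[n]^2$ a bijection from $\{a:\pi_a(u)=v\}$ to $\{b:\pi'_b(u)=v\}$. For fixed $u$, these bijections combine into a permutation $\alpha_u$ of $[j]$. For fixed $v$, they combine into a permutation $\beta_v$ of $[j]$. Each $\pi_a$ restricts to a bijection
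$$
\{u:\alpha_u(a)=b\}\longrightarrow\{v:\beta_v(a)=b\}.
$$
Call the common size of these two sets $y_{ab}$. The permutations $\alpha_u,\beta_v$ and these restrictions determine the original pair. Therefore
$$
\mathcal N\le\sum_yN(y)^2\prod_{a,b}y_{ab}! .
$$
Here $y$ ranges over the $j\times j$ nonnegative integer matrices with all row and column sums $n$, and $N(y)$ counts the $n$-tuples of $j\times j$ permutation matrices with sum $y$.

Carlen, Lieb and Loss [CLL] proved that a $j\times j$ matrix whose rows are Euclidean unit vectors has permanent at most $j!/j^{j/2}$ in modulus. Apply this to $z_{ab}=\sqrt{y_{ab}/n}$. Since $N(y)\prod z_{ab}^{y_{ab}}\le(\operatorname{per}z)^n$, we obtain
$$
N(y)^2\prod_{a,b}(y_{ab}/n)^{y_{ab}}\le(j!^2/j^j)^n .
$$
We have $y_{ab}!\le3n(y_{ab}/e)^{y_{ab}}$ and $(n/e)^n\le n!$, and there are at most $(n+1)^{j^2}$ matrices $y$. Hence
$$
\frac{\mathcal N}{(n!)^j}\le\Big(\frac{j!^2}{j^j}\Big)^ne^{O(j^2\log n)} .
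$$
By (2.3), the first factor is $\prod_{d\le j}S_d$. The lemma now follows from (3.12). $\square$

By Lemma 3, each $A_d$ is typical except with probability $e^{-n}$, and always $0\le\log\operatorname{per}A_d\le n\log n$. Lemma 4 therefore gives
$$
\sum_{d=j+1}^D\mathbb E\log\operatorname{per}A_d\le\sum_{d=j+1}^D\log S_d+O(n^{49/50}\log n).
$$
Inserting this and Lemma 5 into (3.6) proves (3.5), and with it part iii). $\square$
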